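# A linear threshold for teaching erasing pattern languages, and the undecidability of their equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao proved that, over an infinite alphabet, every pattern of variable frequency at most $m$ has a finite teaching set, with a superexponential bound on its size. We show that $2m+3$ letters suffice, and that for $m\ge2$ the worst-case size for patterns of length $n$ is then $n^{\Theta(m)}$. Linearly many letters are also necessary: over $z\ge2$ letters, finite teaching sets fail to exist once $m\ge 20z+64$. The construction used for this also shows that, over every finite alphabet with at least two letters, erasing pattern languages are not learnable from positive data and their equivalence problem is undecidable.

## 1. Introduction

Fix an alphabet $\Sigma\supseteq\{0,1\}$ of size $z$, where $2\le z\le\infty$. A *pattern* is a nonempty word of variables and letters of $\Sigma$ (constants). All morphisms fix the letters of $\Sigma$, and a *substitution* is a morphism into $\Sigma^*$. The *erasing pattern language* $L(\pi)$ is the set of images of $\pi$ under substitutions. Membership is decidable by finite search. If $\varphi(\pi)=\tau$ for a morphism $\varphi$, then $L(\tau)\subseteq L(\pi)$. Patterns are *equivalent* if they have the same language. We write $\pi(\varepsilon)$ for $\pi$ with all variables erased.

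Let $\Pi_m$ be the class of patterns in which each variable occurs at most $m$ times. A *teaching set* for $\pi\in\Pi_m$ is a set of words, labelled by membership in $L(\pi)$, such that every $\tau\in\Pi_m$ consistent with the labels is equivalent to $\pi$. Its least size is $\mathrm{TD}_m(\pi)$.

A *telltale* of $L$ in a class of languages is a finite $S\subseteq L$ such that no $L'$ in the class satisfies $S\subseteq L'\subsetneq L$. By Angluin's theorem [1], an indexed family of nonempty languages with uniformly decidable membership is learnable in the limit from positive data if and only if telltales can be uniformly enumerated. "Learnable" always refers to this model.

### Previous results

**Teaching.** Without a frequency bound, only very special patterns have finite teaching sets when $z\ge4$ [2]. For $z=\infty$, Gao [5, Theorem 20] proved that a pattern $\pi\in\Pi_m$ of length $n$ with $k\ge1$ variables satisfies
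$$\mathrm{TD}_m(\pi)=O\big((D+1)^D\big),\qquad D=m(4mk+n+2).$$
For $z=2$ and $m\ge4$, Gao gave a pattern with no finite teaching set [5, Theorem 21]. Finite alphabets with $z\ge3$ were left open. Gao also conjectured that $\mathrm{TD}_m$ is unbounded for $z=\infty$ and some $m$. A second conjecture was that, over some finite alphabet and for some $m$, the teaching dimension is unbounded on the $m$-*quasi-regular* patterns, in which each variable occurs exactly $m$ times.

**Learning.** Reidenbach [13, 14, 15] proved that erasing pattern languages are not learnable for $z\in\{2,3,4\}$, leaving larger finite alphabets open. The recent account [10] lists the same three cases.

**Equivalence.** The decidability of equivalence has been open since [7, 8], and is still listed as open in [6]. Inclusion is undecidable for every finite $z\ge2$ [4]. Equivalence is known to become undecidable when regular or length constraints are added (see [11]). Ohlebusch and Ukkonen [12] conjectured that, for $z\ge3$, equivalent patterns are morphic images of each other. Reidenbach [13] refuted this for $z=3,4$.

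### New results

**Theorem 1.** Let $z\ge2m+3$. From $\pi\in\Pi_m$ of length $n$ one can compute a teaching set of size $(m+n)^{O(m)}$, with at most $n+2$ positive examples. The implied constant is absolute. Moreover, $\Pi_m$ is learnable, and equivalence is decidable on $\Pi_m$.

**Theorem 2.** Let $m\ge2$ and $k\ge1$. Put $\ell=1$ if $z\ge mk$, and $\ell=2\lceil\log_2(mk)\rceil+3$ otherwise. Some variable-free pattern of length $mk\ell$ needs at least $(k+1)^m/2$ examples, even within the class of $m$-quasi-regular patterns.

Thus for $m\ge2$, $z\ge2m+3$ and large $n\ge m^2$, the maximum of $\mathrm{TD}_m(\pi)$ over $|\pi|\le n$ is $n^{\Theta(m)}$. Theorem 2 also proves both of Gao's conjectures, for all $m,z\ge2$.

**Theorem 3.** Let $z$ be finite and $m\ge20z+64$. Some pattern in $\Pi_m$ has neither a finite teaching set nor a telltale in $\Pi_m$. In particular, erasing pattern languages are not learnable over any finite alphabet with at least two letters.

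**Theorem 4.** There is an absolute constant $C$ such that equivalence is undecidable on $\Pi_m$ whenever $z$ is finite and $m\ge Cz$. In particular, equivalence of erasing pattern languages is undecidable over every fixed finite alphabet with at least two letters.

So finite teachability, learnability and decidability of equivalence all break down at variable frequency $\Theta(z)$. We do not determine the exact thresholds. For $z=2$, Gao's bound $m\ge4$ remains better than the one in Theorem 3.

Several standard ideas are used below. Recovering morphisms from uniquely recognisable factors goes back at least to [8, 12], and the private-letter argument follows [15]. Describing invalid computations by finitely many defects follows [4, 8]. The arithmetic encoding of machines follows [3, 9]. The main new tools are Lemmas 5 and 7.

## 2. Polynomial teaching sets

Gao [5, Lemma 19] tests a competing pattern on sets of variables whose size grows with the target. We show that sets of five variables suffice.

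### 2.1 A Helly-type lemma

A *gap system* is a finite system of word equations $\rho\lambda=W$. Here $\rho$ comes from one family of unknowns, $\lambda$ comes from a disjoint family, and $W$ is a given word. Some unknowns may be required to be empty. The *projection* onto a set $S$ of symbols replaces each $W$ by $W|_S$, the word obtained by deleting all symbols outside $S$.

**Lemma 5.** A gap system is solvable if all its projections onto at most five symbols are solvable.

*Proof.* Let $P_\rho$ be the longest common prefix of the right sides of the equations containing $\rho$, or $\varepsilon$ if $\rho$ is required to be empty. There is a set $A_\rho$ of at most two symbols such that, in every solution of a projection onto $S\supseteq A_\rho$, the value of $\rho$ is a prefix of $P_\rho|_S$. Indeed, if $\rho$ must be empty or some right side equals $P_\rho$, take $A_\rho=\emptyset$. Otherwise take two different symbols that follow $P_\rho$ in these right sides. Define $Q_\lambda$ and $A_\lambda$ symmetrically, using suffixes.

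Add up the lengths in solutions of all one-symbol projections. This gives integers $N_\rho,N_\lambda$ with $N_\rho+N_\lambda=|W|$ for every equation.

Regard the equations as edges of a bipartite graph on the unknowns. Consider a path from any $\rho$ to any $\lambda$, with right sides $W_1,\dots,W_{2j+1}$. For each symbol $y$, a solution of the projection onto $A_\rho\cup A_\lambda\cup\{y\}$ gives
$$\sum_i(-1)^{i+1}|W_i|_y\le |P_\rho|_y+|Q_\lambda|_y ,$$
where $|\cdot|_y$ counts occurrences of $y$. Summing over $y$ gives
$$N_\rho+N_\lambda\le|P_\rho|+|Q_\lambda|$$
whenever $\rho$ and $\lambda$ lie in the same component.

In each component let $\delta=\max_\rho(N_\rho-|P_\rho|)$. Subtract $\delta$ from every $N_\rho$ and add it to every $N_\lambda$. The length equations still hold, and now $N_\rho\le|P_\rho|$ and $N_\lambda\le|Q_\lambda|$. Also $N_\rho=|W|-N_\lambda\ge|W|-|Q_\lambda|\ge0$, and likewise $N_\lambda\ge0$. The prefixes of $P_\rho$ and suffixes of $Q_\lambda$ of these lengths solve the system. ∎

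### 2.2 Base words and probes

Assume $z\ge2m+3$. Call $\pi$ *rigid* if every morphism $\varphi$ with $\varphi(\pi)=\pi$ fixes all variables of $\pi$. By comparing lengths, a morphism violating this erases some variable. Deleting that variable gives a shorter equivalent pattern in $\Pi_m$. We may therefore effectively replace the target by a rigid one. Write
$$\pi=s_1\cdots s_n=\pi_0c_1\pi_1\cdots c_k\pi_k,$$
where the $s_e$ are symbols, the $c_j$ are letters, and the $\pi_j$ are possibly empty words of variables.

Call a word $u_0c_1u_1\cdots c_ku_k$ *clean* if each $u_j$ avoids the displayed letters bounding it. The leftmost and rightmost embeddings of $c_1\cdots c_k$ as a subsequence are then both the displayed one. Hence:

> (∗) If $\tau(\varepsilon)=c_1\cdots c_k$ and $g(\tau)$ is a clean word, then the constants of $\tau$ are matched to the displayed letters.

A *run* is a maximal factor consisting of equal letters. A *marker* is a word $ab^ja$ with letters $a\ne b$. Its *core* is the run $b^j$, and its *exponent* is $j$. Put
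$$t=2(n+15m+1)+1.$$

A letter is *allowed* for a variable $x$ if it bounds no $\pi_j$ containing $x$. At most $2m$ letters are not allowed. Choose allowed letters $a_x\ne b_x$ and $d_x$. Let $h(x)$ consist of $t$ markers $a_xb_x^ja_x$, then $d_x$, then $t$ more such markers. Over all variables, use pairwise distinct exponents in the interval $(n+2,\,n+2+2tn]$.

We call $w=h(\pi)$ a *base word*. It is clean and has length $(m+n)^{O(1)}$. Its runs other than the cores have length at most $\max(n,3)$. Its $n$ *anchors* are the displayed constants and the central letters $d_x$, one for each $s_e$.

Suppose $\sigma$ is obtained by inserting variables into $w$. The anchors divide $\sigma$ into $n+1$ gaps. Let $W_e$ be the word of variables in gap $e$. Define the gap system
$$E(\sigma):\qquad \rho_{s_e}\lambda_{s_{e+1}}=W_e\quad(0\le e\le n).$$
Here $s_0,s_{n+1}$ are dummy symbols, and $\rho_s,\lambda_s$ must be empty unless $s$ is a variable.

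Call $\sigma$ a *probe* if only the variables $y_1,\dots,y_5$ are inserted, each at most $m$ times. Listing the insertions from left to right shows that there are at most $(5|w|+6)^{5m}$ probes.

Given a probe, choose for each $y_i$ two distinct letters that differ from the nearest displayed constants on both sides of each occurrence of $y_i$. Replace $y_i$ by a product of $t$ markers on these letters, using $5t$ distinct exponents greater than $|w|+2$. The result is a clean word $\sigma^*\in L(\sigma)$.

**Lemma 6.** Let $\sigma$ be a probe and let $g(\pi)=\sigma^*$. Then:

1. for each $e$, the factor $g(s_e)$ contains the $e$-th anchor, at an offset depending only on the symbol $s_e$;
2. $E(\sigma)$ is solvable.

*Proof.* Call the following boundary points *special*: in $\sigma^*$, the ends of the factors $g(s_e)$ and of the inserted words; in $w$, the insertion points. There are at most $n+1+15m$ of them. A run *touches* a point that lies inside it or at one of its ends. A number is *spoiled* if it is the length of a run of $w$ or $\sigma^*$ touching a special point. Fewer than $t$ numbers are spoiled.

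A run of $\sigma^*$ touching no special point is a run of $w$ or of an inserted word. A run of $w$ touching no special point survives as a run of $\sigma^*$. So for an unspoiled exponent $j$, the runs of length $j$ in $\sigma^*$ are exactly the cores of exponent $j$, one for each occurrence of the corresponding variable. Each lies strictly inside some factor $g(s_e)$. It can be recognised from that factor alone, as a run of length $j$ touching neither end.

(1) For constants, use (∗). For each variable $x$ of $\pi$, select an unspoiled exponent in the left half of $h(x)$. Let $\varphi(x)$ list, in order, the variables whose selected cores occur inside $g(x)$. By the preceding paragraph and (∗), $\varphi(\pi)=\pi$. By rigidity, $\varphi$ is the identity. Hence, for a variable $s_e$, the factor $g(s_e)$ contains exactly one selected core, namely the one coming from position $e$. Its offset is determined by the word $g(s_e)$.

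The same holds for exponents selected in the right halves. So $g(s_e)$ contains the anchor between its two selected cores.

It remains to locate this anchor. Every run of $\sigma^*$ other than an inserted core has length at most $|w|+2$, because an inserted letter can occur only at one of its ends. Thus the inserted letters are exactly those in or next to runs longer than $|w|+2$. Between the two selected cores, they can be recognised from $g(s_e)$ alone. The number of non-inserted letters between the left core and the anchor depends only on $s_e$. This proves (1).

(2) Split $g(x)=u_xd_xv_x$ at the anchor. Select an unspoiled exponent for each $y_i$. Let $\lambda_x$ and $\rho_x$ list the variables $y_i$ whose selected cores lie in $u_x$ and $v_x$, respectively. Gap $e$ of $\sigma^*$ is $v_{s_e}u_{s_{e+1}}$, where $u_s=v_s=\varepsilon$ for non-variables. Reading its selected cores gives $\rho_{s_e}\lambda_{s_{e+1}}=W_e$. ∎

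### 2.3 Proof of Theorem 1

Fix a base word $w$. For each variable $x$ of $\pi$, also fix a base word $w_x$ in which $d_x$ is *private*: it differs from every marker letter and from $d_{x'}$ for all $x'\ne x$. This is possible because every variable has at least three allowed letters. The sample consists of:

- the positive examples $\pi(\varepsilon)$, $w$, and all $w_x$;
- as negative examples, all words obtained by deleting between $1$ and $m$ letters from $\pi(\varepsilon)$;
- as negative examples, all $\sigma^*\notin L(\pi)$, where $\sigma$ is a probe over $w$.

The sample is computable and correctly labelled. Its size is at most
$$n+2+(n+1)^m+(5|w|+6)^{5m}=(m+n)^{O(m)}.$$
Let $\tau\in\Pi_m$ be consistent with it.

*Step 1: $\tau(\varepsilon)=\pi(\varepsilon)$.* Take $g$ with $g(\tau)=\pi(\varepsilon)$. If some variable of $\tau$ had a nonempty value, deleting one letter of that value would put a negative example in $L(\tau)$.

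*Step 2: some morphism maps $\pi$ to $\tau$.* Take $g$ with $g(\tau)=w$. Let $\hat\tau$ be the image of $\tau$ under $y\mapsto y\,g(y)$. It is $w$ with variables inserted. By (∗), deleting from $\hat\tau$ all letters except the displayed constants gives $\tau$.

Keep at most five of the variables of $\hat\tau$ and erase the others. After renaming, the result is a probe $\sigma$ that is a morphic image of $\tau$. Thus $\sigma^*\in L(\tau)$, and consistency gives $\sigma^*\in L(\pi)$. By Lemma 6, the corresponding projection of $E(\hat\tau)$ is solvable.

By Lemma 5, $E(\hat\tau)$ has a solution. The morphism $\varphi(x)=\lambda_x\rho_x$ satisfies $\varphi(\pi)=\tau$, and each $\varphi(x)$ consists of variables.

*Step 3: some morphism maps $\tau$ to $\pi$.* Fix $x$ and take $g$ with $g(\tau)=w_x$. Apply Lemma 6(1) to $g\circ\varphi$ and the probe over $w_x$ with no insertions. It shows that the private letter occurs exactly once in $g(\varphi(x))$, and does not occur in $g(\varphi(x'))$ for any variable $x'\ne x$.

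Hence some variable $v^{(x)}$ occurs exactly once in $\varphi(x)$ and in no other $\varphi(x')$. Let $\psi$ send each $v^{(x)}$ to $x$ and erase all other variables. Then $\psi(\tau)=\psi(\varphi(\pi))=\pi$.

Therefore $L(\tau)=L(\pi)$. To decide equivalence, test consistency with the sample. Its positive part is a computable telltale, because a sublanguage of $L(\pi)$ contains no negative example. Learnability follows from [1]. ∎

## 3. Proof of Theorem 2

Choose $mk$ distinct codewords $C_{j,i}$, for $1\le j\le m$ and $1\le i\le k$, that have length $\ell$ and are *unbordered*: no nonempty proper prefix is a suffix. If $z\ge mk$, use single letters. Otherwise use words $00\,1b_1\,1b_2\cdots1b_p\,1$ with bits $b_i$ and $p=\lceil\log_2(mk)\rceil$.

The target is $w=S_1\cdots S_m$, where $S_j=C_{j,1}\cdots C_{j,k}$. For $I=(i_1,\dots,i_m)\in\{0,\dots,k\}^m$, form $\tau_I$ by inserting the variable $y$ after the first $i_j$ codewords of each $S_j$. Then $L(\tau_I)\supsetneq\{w\}$, so a teaching set must contain a negative example from each $L(\tau_I)$. It suffices to show that for every $v\neq w$ the set
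$$\mathcal I=\{I:v\in L(\tau_I)\}$$
has at most two elements.

For $I\in\mathcal I$, let $u_I$ be the value of $y$ that produces $v$. All $u_I$ have the same positive length, so the $m$ segments occupy the same intervals of $v$ for all $I$. If $I,I'\in\mathcal I$ and $i_j<i'_j$, comparing segment $j$ gives
$$u_IZ=Zu_{I'},\qquad Z=C_{j,i_j+1}\cdots C_{j,i'_j}.$$
If $|u_I|<\ell$, the first codeword of $Z$ has period $|u_I|$ and hence a border. So $|u_I|\ge\ell$. It follows that $u_I$ begins with $C_{j,i_j+1}$ and $u_{I'}$ ends with $C_{j,i'_j}$.

The codewords are distinct. So each $I\in\mathcal I$ has at most one coordinate below that coordinate's maximum on $\mathcal I$, and at most one coordinate above its minimum. In particular, at most two coordinates vary on $\mathcal I$.

If two coordinates vary, each $I$ takes the minimum in one and the maximum in the other, which leaves two possibilities. If exactly one varies, a constant coordinate exists because $m\ge2$, and it shows that all $u_I$ coincide. Their first codeword then determines the varying coordinate unless that coordinate is maximal. In all cases $|\mathcal I|\le2$. ∎

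## 4. Making a variable conditionally redundant

From now on $\Sigma$ is finite, and each occurrence of $\square$ denotes a new variable used nowhere else.

Let $\beta_1,\dots,\beta_r$, with $r\ge1$, be patterns. We call them *tests* and rename their variables to be pairwise disjoint. A word $X$ is *caught* if it has a prefix in some $L(\beta_i)$. It is *safe* if for every $i$ there is a word $V_i=XU_i0$ such that:

- $V_i$ has no factor $111$;
- $\beta_i(\varepsilon)$ is a subsequence of $U_i$;
- no prefix of $V_i$ lies in $L(\beta_i)$.

**Lemma 7.** From the tests one can compute a pattern $P$ with a distinguished variable $x$ such that:

**(a)** If $h(x)$ is caught, then $h(P)=g(P)$ for some substitution $g$ with $g(x)=\varepsilon$.

**(b)** If $X$ is safe, there is a substitution $h$ with $h(x)=X$ such that $g(P)=h(P)$ implies $g(x)=X$.

**(c)** The variable $x$ occurs $5r+1$ times. The variables of the tests keep their frequencies. Every other variable occurs at most seven times.

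*Proof.* Introduce new variables $x,e_i,p_i,q_i,f_{i,j}$. If $\beta_i$ consists of the symbols $b_1\cdots b_k$, put
$$\tilde\beta_i=f_{i,0}\,b_1\,f_{i,1}\cdots b_k\,f_{i,k},\qquad F_i=f_{i,0}f_{i,1}\cdots f_{i,k}.$$
For each $i$, form the four *control blocks*
$$e_ie_i\,\square,\qquad \square\,xF_i,\qquad \square\,xF_ie_i,\qquad x\tilde\beta_i\,\square .$$
Also form the *chain blocks*
$$\begin{aligned}
A_i&=\square\,e_ip_i\,x\,q_ie_i\,\square &&(1\le i\le r),\\
B_0&=x\,q_1e_1\,\square,\\
B_i&=\square\,e_ip_i\,x\,q_{i+1}e_{i+1}\,\square&&(1\le i<r),\\
B_r&=\square\,e_rp_r\,x .
\end{aligned}$$
Let $P$ list all blocks in any order, separated by the constant word $01^K0$, where $K=2\max_i|\beta_i|+6$. Property (c) is immediate.

There is one more $B$-block than there are $A$-blocks. This will determine $x$ as long as all $e_i$ keep their values. A matching test lets us erase one link of the chain, after which neighbouring variables can absorb $x$.

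**Proof of (a).** Suppose $X=h(x)$ has a prefix in $L(\beta_i)$. Define $g$ by changing $h$ as follows.

- Erase $x,e_i,p_i,q_i$ and all variables of $F_i$.
- Give the variables of $\beta_i$ values that make $g(\beta_i)$ a prefix of $X$.
- For $j\ne i$, put $g(f_{j,0})=Xh(f_{j,0})$.
- For $j<i$, put $g(q_j)=Xh(q_j)$.
- For $j>i$, put $g(p_j)=h(p_j)X$.

The *body* of a block is the block without its displayed squares. For $j\ne i$, the bodies of $A_j$ and of the control blocks of index $j$ have the same image under $g$ and $h$. So does the body of $B_j$ for $j\notin\{i-1,i\}$.

The bodies of $A_i$ and of the first three control blocks of index $i$ are erased. The body of the fourth control block is mapped to a prefix of its old image, and so is the body of $B_{i-1}$. Both of these blocks end in a square. The body of $B_i$ is mapped to a suffix of its old image, and $B_i$ begins with a square.

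In every block, the squares can therefore absorb the remaining letters. This gives $g(P)=h(P)$.

**Proof of (b).** Put $H=0111$, $h(x)=X$ and $h(e_i)=H$. Erase all squares, all $p_i,q_i$, and all variables of the tests. Since $\beta_i(\varepsilon)$ is a subsequence of $U_i$, we can choose the values of the $f_{i,j}$ so that
$$h(x\tilde\beta_i)=V_i\quad\text{and}\quad h(F_i)\text{ ends in }0.$$

The word $h(xF_i)$ is $V_i$ with at most $|\beta_i|$ letters deleted. Its runs of ones therefore have length at most $2|\beta_i|+2$. Runs of ones in $HXH$ have length at most five. So no block image contains $1^K$, and the only occurrences of the separator in $h(P)$ are the displayed ones. Consequently, if $g(P)=h(P)$, then $g$ and $h$ agree on every block.

By the first control block, $g(e_i)^2$ is a prefix of $01110111$. Thus $g(e_i)\in\{\varepsilon,H\}$.

Suppose $g(e_i)=\varepsilon$. By the second and third control blocks, $g(xF_i)$ is a suffix both of a word ending in $0$ and of a word ending in $1$. It is therefore empty. The fourth control block now makes $g(\beta_i)$ a prefix of $V_i$, contradicting safety. Hence $g(e_i)=H$ for all $i$.

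Since $X$ has no factor $111$, the only occurrences of $H$ in $HXH$, $XH$ and $HX$ are the displayed ones. The chain blocks thus give
$$g(p_ixq_i)=X\quad(1\le i\le r)$$
and
$$g(xq_1)=X,\qquad g(p_ixq_{i+1})=X\quad(1\le i<r),\qquad g(p_rx)=X.$$
Add the lengths in the last $r+1$ equations and subtract those in the first $r$. This gives $|g(x)|=|X|$. Since $g(xq_1)=X$, we conclude that $g(x)=X$. ∎

For a word $\gamma$ of new variables, let $P[\gamma]$ be $P$ with $x$ replaced by $\gamma$. Then
$$L(P[\gamma])=\{h(P):h(x)\in L(\gamma)\},$$
and $L(\gamma)$ always contains $\varepsilon$. Both applications use the following three observations.

**(O1) Letter tests.** For every $c\in\Sigma\setminus\{0,1\}$ we use the test $s\,c\,s'\,s\,c$, where $s,s'$ are variables. It catches $Y^2$ and $Y^3$ whenever $Y$ contains $c$. If $X$ is nonempty, binary and has no factor $111$, then $V=Xcc0$ meets the safety conditions for this test. Indeed, a matching prefix would use both letters $c$, forcing $s=X$ and $s's=\varepsilon$.

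**(O2) Binary tests.** Suppose $Y$ contains both $0$ and $1$, and the constants of $\beta$ are binary. If $Y^\omega=YYY\cdots$ has no factor $111$ and no prefix in $L(\beta)$, then a long prefix of $Y^\omega$ ending in $0$ meets the safety conditions for $\beta$, with $X=Y^2$ or $X=Y^3$.

**(O3) Unique factors.** Suppose every variable of a nonempty word of variables $\gamma$ occurs at least twice, and $Y\in L(\gamma)$. Then fewer than $|\gamma|$ words of the form $10^j1$ occur exactly once in $Y$. To see this, note that such a factor cannot lie within the image of one variable occurrence. So it has one of the $|\gamma|-1$ boundaries in its interior, and distinct such factors have no common interior point.

## 5. Proof of Theorem 3

Apply Lemma 7 to the $z-2$ letter tests and the five tests
$$1,\qquad 00,\qquad \square010,\qquad \square111,\qquad \square10ss1 .$$
Then $r=z+3$, so $x$ occurs $5z+16$ times. For $k\ge1$, put
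$$\gamma_k=y_0\,y_1^2\cdots y_k^2\,y_0,\qquad L_k=L(P[\gamma_k^2]),\qquad L_\infty=L(P[y^2]).$$
All these patterns have variable frequency at most $4(5z+16)=20z+64$. Clearly $L_1\subseteq L_2\subseteq\cdots\subseteq L_\infty$.

*The union of the $L_k$ is $L_\infty$.* Consider $h(P)$ with $h(x)=Y^2$. If $Y$ is empty or $Y^2$ is caught, then $h(P)\in L_1$, using Lemma 7(a) in the second case.

Otherwise $Y$ is binary and begins with $01$. Every run of $Y^\omega$ except the first, together with its two neighbouring letters, has length at most $|Y|+1$. It therefore occurs with these neighbours in $Y^2$. By the last three tests, all these runs have even length.

Write $Y=0Z$. The factor $Z0$ of $Y^\omega$ starting at the second position consists of complete runs, so $Z0\in\{00,11\}^*$. Thus $Y\in0\{00,11\}^*0$. Hence $Y\in L(\gamma_k)$ and $h(P)\in L_k$ for some $k$.

*No $L_k$ equals $L_\infty$.* Let $N=|\gamma_k|$ and
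$$Y=0\;11\,0^4\,11\,0^6\cdots11\,0^{2N+2}\,11\;0 .$$
The word $Y^\omega$ begins with $01$ and contains neither $010$ nor $111$. It has an even number of zeros between any two ones, so it contains no instance of $10ss1$. By (O1) and (O2), $Y^2$ is safe.

By (O3), $Y\notin L(\gamma_k)$, so $Y^2\notin L(\gamma_k^2)$. Lemma 7(b) now gives a word in $L_\infty\setminus L_k$.

Every finite labelled sample consistent with $L_\infty$ is therefore consistent with some proper sublanguage $L_k$. So $P[y^2]$ has no finite teaching set and no telltale. ∎

## 6. Proof of Theorem 4

### 6.1 A fixed iteration

By Minsky [9, Chapter 14], there is a deterministic two-counter machine for which halting from a given configuration is undecidable. Each step may test a counter for zero, and changes at most one counter by one. Number the states $1,\dots,Q$, where $Q\ge2$ is the only halting state.

Write each integer $n\ge1$ uniquely as $Q(M-1)+q$ with $M\ge1$ and $1\le q\le Q$. It represents the state $q$, with counter values the exponents of $2$ and $3$ in $M$. Put $T(n)=0$ if $q=Q$. Otherwise put
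$$T(n)=Q(5\theta M-1)+q',$$
where $q'$ is the next state and $\theta\in\{1,2,3,\frac12,\frac13\}$ performs the counter update.

The factor $5$ ensures that either $T(n)=0$ or $T(n)>n$. Also $T(1)\ne0$. With $d=6Q$, the step taken depends only on $n\bmod d$. So there are nonnegative integers $a_\mu,b_\mu$ with
$$T(dk+\mu)=a_\mu k+b_\mu\qquad(k\ge0,\ 1\le\mu\le d).$$

Say that $n$ *halts* if some iterate of $T$ sends it to $0$. This property is undecidable. If $n$ halts, with orbit $n=n_1<\dots<n_l$ and $T(n_l)=0$, define
$$Y(n)=1\;10^{n_1}\,10^{n_2}\cdots10^{n_l}.$$
Both letters occur at least twice in $Y(n)$.

### 6.2 The tests

Given $N\ge1$, take the letter tests and the *format tests*
$$0,\qquad10,\qquad\square111,\qquad110^{N+1},\qquad\square11\square11\square11\square11 .$$
For each $\mu$, writing $a=a_\mu$ and $b=b_\mu$, add the following *step tests*, with variables $s,t$:
$$\begin{aligned}
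&\square\,1\,s^d0^\mu\,1\,s^a0^{b+1},\\
&\square\,1\,s^d0^\mu\,1\,0^j\,1&&(0\le j<b),\\
&\square\,1\,s^dt^d0^{d+\mu}\,1\,s^a0^{b+j}\,1&&(0\le j<a).
\end{aligned}$$

**Claim A.** If $Y\ne\varepsilon$ and $Y^3$ is not caught, then $Y=Y(n)$ for some halting $n\le N$.

*Proof.* The letter and format tests show that $Y$ is binary, begins with $110$, ends with $0$, and contains $11$ only once. Thus $Y=1\,10^{n_1}\cdots10^{n_l}$, where all $n_i\ge1$ and $n_1\le N$. Put $n_{l+1}=0$. For every $i\le l$, the word $Y^3$ contains $10^{n_i}10^{n_{i+1}}1$.

Write $n_i=dk+\mu$, and suppose $n_{i+1}\ne ak+b$.

- If $n_{i+1}>ak+b$, the first step test matches with $s=0^k$.
- If $n_{i+1}<b$, a test of the second kind matches with $s=0^k$.
- Otherwise $n_{i+1}=ak'+b+j$ with $0\le k'<k$ and $0\le j<a$. A test of the third kind matches with $s=0^{k'}$ and $t=0^{k-k'-1}$.

Each case is excluded, so $n_{i+1}=T(n_i)$ for all $i\le l$. ∎

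**Claim B.** If $n\le N$ halts, then $Y(n)^3$ is safe.

*Proof.* Put $Y=Y(n)$. Observation (O1) handles the letter tests, and (O2) handles the first four format tests. For the fifth, take $V=Y^3(10)^80$, which contains $11$ only three times.

For the step tests we again use (O2). Suppose a prefix of $Y^\omega$ is an instance of a step test, and suppose the value $u$ of $s$ or $t$ contains a $1$. Since $d\ge3$, the word $u^3$ is a factor of $Y^\omega$. So some word $10^j1$, with $j\ge0$, occurs at two positions at distance $|u|$.

The numbers $0,n_1,\dots,n_l$ are distinct, so each such word occurs at most once per period of $Y^\omega$. Hence $|Y|$ divides $|u|$. Replacing that variable's value by $\varepsilon$ therefore yields another prefix of $Y^\omega$ that is an instance of the test.

We may thus assume that $s$ and $t$ have values in $0^*$. The test then exhibits a factor $10^\nu1$, with $\nu\ge1$, followed by a maximal (possibly empty) block of zeros whose length is not $T(\nu)$. No such factor occurs in $Y^\omega$. ∎

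### 6.3 The reduction

Let $P_N$ be the pattern that Lemma 7 constructs from these tests. Let $\Gamma$ be the set of nonempty words of new variables in which each variable occurs two or three times.

For $\gamma\in\Gamma$ we always have $L(P_N[\gamma^3])\subseteq L(P_N[y^3])$. Moreover, $Y^3\in L(\gamma^3)$ if and only if $Y\in L(\gamma)$. Lemma 7 and the two claims therefore give
$$L(P_N[\gamma^3])=L(P_N[y^3])\iff Y(n)\in L(\gamma)\text{ for every halting }n\le N.\tag{1}$$

Some $\gamma\in\Gamma$ satisfies the right side. For each of the finitely many words $Y(n)$, partition the occurrences of each letter into groups of two or three, and replace each group by a new variable. Then concatenate the resulting words. If no $n\le N$ halts, any $\gamma$ works.

The number of tests is $r=z+O(1)$, and their variable frequencies are $O(1)$. These constants depend only on the fixed machine and not on $N$. By Lemma 7(c), both patterns in (1) have variable frequency at most
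$$9(5r+1)+O(1)\le Cz$$
for an absolute constant $C$.

Suppose equivalence were decidable on $\Pi_m$ for some $m\ge Cz$. Given $N$, enumerate $\Gamma$ until a word $\gamma$ satisfying the left side of (1) is found. This search terminates.

If $N$ halts, with orbit $n_1<\dots<n_l$, then $Y(N)\in L(\gamma)$. The $l-1$ factors $10^{n_i}1$ with $i<l$ each occur exactly once in $Y(N)$, so (O3) gives $l\le|\gamma|$. We can thus decide whether $N$ halts by iterating $T$ at most $|\gamma|$ times. This is a contradiction. ∎

Whether two patterns are morphic images of each other is decidable. Theorem 4 therefore also refutes the Ohlebusch–Ukkonen conjecture for every finite alphabet of size at least three.
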